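# Stability of receding Kerr black holes in the full subextremal range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any finite number of subextremal Kerr black holes, far apart and receding with distinct velocities, form a nonlinearly stable final state of the Einstein vacuum equations. The masses, spins and velocities are otherwise arbitrary, and no symmetry is assumed. For a nonempty open set of hyperboloidal data, each black hole converges to a nearby Kerr solution, the holes separate linearly in time, and every causal geodesic that enters no black hole is future complete. The result applies in particular to asymptotically flat data with an exact Kerr end. The only inputs on black hole perturbations are known results for the Teukolsky equations on exact Kerr.

## 1. Introduction

### 1.1. Final state conjecture and rough statement of the main result

#### 1.1.1. Einstein vacuum equations and Kerr solution

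We study $\mathrm{Ric}(g)=0$ in four dimensions. We write $g_b$ for the Kerr metric with parameters $b=(m,a)$, where $a\in\mathbb R^3$ and $|a|<m$. Its horizon radii are $r_\pm=m\pm\sqrt{m^2-|a|^2}$.

#### 1.1.2. Final state conjecture

Kerr stability is the one-body, perturbative case of the following expectation.

**Conjecture 1.1.** *Generic isolated vacuum systems settle down to finitely many Kerr black holes moving away from each other, plus decaying radiation.*

The conjecture presupposes that final states with several black holes occur and are stable.

#### 1.1.3. First version of the main result

**Theorem 1.2 (Main theorem, rough version).** *Vacuum data close to $N$ subextremal Kerr black holes, which recede with distinct velocities and are sufficiently far apart, settle down to $N$ Kerr black holes with nearby parameters which recede forever.*

### 1.2. Previous results

#### 1.2.1. One black hole

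Kerr stability for $|a|\ll m$ is due to Klainerman–Szeftel, Giorgi–Klainerman–Szeftel and Shen; see [KS, GKS]. The full subextremal range was treated by Hintz [H1] for data with a polyhomogeneous expansion. Szeftel [Sz], using work with Ma [MS], treated general $O(r^{-3/2-})$ perturbations.

#### 1.2.2. Several black holes

Many-body initial data were built by Chruściel–Delay [CD] and Chruściel–Corvino–Isenberg [CCI]. Shen–Wan [SW1, SW2] constructed data in which several trapped regions form, and asked whether the black holes can remain separate forever. Hintz glued small black holes into compact spacetime regions [H2], and constructed many-black-hole spacetimes with positive cosmological constant [H3]. We know of no earlier stability theorem for a vacuum final state with $N\ge2$ and zero cosmological constant.

### 1.3. Precise statement of the main result and strategy of the proof

#### 1.3.1. Precise version of the main result

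Fix subextremal parameters $b_1,\dots,b_N$. Fix distinct four-velocities $y_1,\dots,y_N$ in the unit hyperboloid $\mathbb H^3$, and a small $c_0>0$ with $\mathrm{dist}(y_i,y_j)\ge100c_0$. Near the ray through $y_i$ we use inertial coordinates $(t,x)$ in which $y_i$ is at rest, and $r=|x|$. For each hole we fix $r_0\in(r_-,r_+)$.

Let $\Sigma$ be the hyperboloid $\tau_0\mathbb H^3$ with the $N$ balls $\{r<r_0\}$ removed. We define a reference metric $\gamma_*$ and second fundamental form $\Theta_*$ on $\Sigma$. Within hyperbolic distance $10c_0$ of $y_i$, they are induced by $g_{b_i}$ on $\{t^2=\tau_0^2+r^2\}$, in the coordinates of Section 2.1. Beyond distance $20c_0$ from all $y_i$, they are those of the hyperboloid. In between we interpolate with a fixed cutoff. As a weight, $r$ is extended to be comparable to $\tau_0$ away from the holes.

Smooth vacuum data $(\gamma,\Theta)$ on $\Sigma$ are *admissible* if
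$$|D^j(\gamma-\gamma_*)|+|D^{j-1}(\Theta-\Theta_*)|\le\tau_0^{-11/4}\,r^{2-\min(j,3)}\,e^{-2\,\mathrm{dist}(y,y_1)},\qquad 0\le j\le k_*.\tag{1.1}$$
Here $D$ is the connection of $\gamma_*$, and the second term is omitted for $j=0$. The mutual tidal fields have size $\tau_0^{-3}$, so (1.1) leaves room for them.

**Theorem 1.3 (Main theorem, precise version).** *There is $k_*$ such that the following holds for all sufficiently large $\tau_0$. The maximal development of any admissible data contains a region $\mathcal M=\bigcup_{\tau\ge\tau_0}\Sigma_\tau$, bounded by $\Sigma$ and by $N$ spacelike hypersurfaces $\mathcal A_i$, with these properties.*

1. *$\mathcal M$ contains $N$ disjoint coordinate regions $\mathcal U_i=\{r_0\le r\le3c_0t\}$, with $\mathcal A_i=\{r=r_0\}$. There are parameters $b_i^\infty=b_i+O(\tau_0^{-9/8})$ such that*
$$|\partial^{\le2}(g-g_{b_i^\infty})|\lesssim t^{-9/8}+r^2t^{-17/8}\quad\text{on }\mathcal U_i.$$
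2. *Outside the $\mathcal U_i$ we have $g=-d\tau^2+\gamma(\tau)$, with $|\mathrm{Riem}|\lesssim\tau^{-17/8}$ and $|\Theta-\gamma/\tau|\lesssim\tau^{-9/8}$.*
3. *The distance in $\Sigma_\tau$ between $\mathcal A_i$ and $\mathcal A_j$, divided by $\tau$, converges. The limit is $\mathrm{dist}(y_i,y_j)+O(\tau_0^{-1/8})$.*
4. *Each $\mathcal A_i$ is foliated by trapped spheres, and a causal curve that crosses it never returns to $\mathcal M$. Every causal geodesic in $\mathcal M$ that reaches no $\mathcal A_i$ is future complete.*

**Proposition 1.4.** *For large $\tau_0$ there are vacuum data that satisfy (1.1) with an extra factor $\frac12$ and are exactly Kerr near each hole and outside a compact set. Admissible data with such an end lie in the development of asymptotically flat data.*

**Remark 1.5.** We do not treat general tails at spacelike infinity, nor the fine structure of null infinity. So the case $N=1$ does not contain the theorems of [Sz, H1]. Those theorems are not used in the proof. The decay rates are not optimal.

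#### 1.3.2. Main intermediary results

Let $W$ be the Weyl tensor, and let $w$ be $W$ minus the Kerr curvatures of the holes. The proof is a bootstrap resting on three results.

- **Proposition 3.5.** On exact Kerr, a suitable combination of Bel–Robinson fluxes points into the black hole at every real frequency.
- **Theorem 5.1.** High derivatives of $W$ grow at most like $\tau^{1/2}$ in $L^2(\Sigma_\tau)$. The exponent does not depend on the number of derivatives.
- **Theorem 6.1.** $\|\nabla w\|_{L^2(\Sigma_\tau)}+\tau^{-1}\|w\|_{L^2(\Sigma_\tau)}\le\tau^{-11/5}$.

#### 1.3.3. Main strategy of the proof

*Decay from expansion.* We regard the holes as sitting at fixed points of the Milne universe, where Bel–Robinson energies [CK] decay by redshift. The hyperboloidal problem goes back to Friedrich [F], and this decay mechanism to Andersson–Moncrief [AM]. Gaussian coordinates were used in this setting by Wang [Wg].

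*Repeated scattering.* A wave may bounce between the holes indefinitely and be amplified by superradiance. However, the amplification is bounded, it is negligible at low frequency, and each trip lowers the frequency. We encode this by adding a first order energy to one of high order $k$. The redshift of the latter beats the amplification. Its multiplier is a truncated version of the $r^p$ multiplier of [DR2].

*Top order.* No loss of derivatives can be afforded at each bounce. Near a hole we therefore compare the Bel–Robinson current with the canonical energy current [HW], which has no bulk term at trapping. Only rays of nonpositive energy then need a propagation estimate, and these are not trapped. The idea of proving boundedness without analysing trapping is from [DR1]. The pairing of a top order estimate with a linear black box is from [DHRT].

*Gauge.* Near each hole, the two Teukolsky scalars measure the distance to the Kerr family. The Kerr frame is transported outward from there, so no modulation equations for the positions are needed.

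### 1.4. Organization of the paper

Section 2 collects known results and Section 3 proves the linear estimates. Section 4 sets up the bootstrap. Sections 5 and 6 prove Theorems 5.1 and 6.1. Section 7 proves Theorem 1.3 and Proposition 1.4.

## 2. Preliminaries

### 2.1. Kerr values and notation

We write $g_b$ in coordinates $(t,x)$ in which $r=|x|$ is the Boyer–Lindquist radius. They are regular across the future horizon, have spacelike $t$-slices, and agree with Boyer–Lindquist coordinates for large $r$. The family is smooth in $b$ and equivariant under rotations. We set $T=\partial_t$. Throughout, $b$ lies in a small neighborhood of some $b_i$.

An orthonormal coframe is denoted by $\theta$, its connection form by $\omega$, and the frame components of the Weyl tensor by $W$. Unless another frame is specified, we use the Gram–Schmidt frame of the chart. As symbols in $r$,
$$\theta_b=(dt,dx)+O(r^{-1}),\qquad\omega_b=O(r^{-2}),\qquad W_b=O(r^{-3}).$$
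We write
$$|u|_j=\sum_{i\le j}|\partial^iu|,\qquad|u|_j^*=r^{-1}|u|+\sum_{1\le i\le j}|\partial^iu|.$$
Cutoff functions are monotone. They, their complements and their derivatives are chosen to have smooth square roots.

A *mode* has time dependence $e^{-i\sigma t}$ with $\sigma$ real. Its norms and integrals are taken per unit time, and Sobolev norms include time derivatives. By Plancherel, time-translation invariant $L^2$ estimates are equivalent to estimates for modes.

Let $\Pi_bV=(\alpha,\underline\alpha)$ be the two extreme components of a Weyl tensor $V$ in the principal null directions of $g_b$, with $\alpha=V(e_4,\cdot,e_4,\cdot)$ and $e_4$ outgoing. The kernel of $\Pi_b$ is the tangent space at $W_b$ to the tensors of type D. Hence $\Pi_b$ annihilates $W_b$, $\partial W_b$, $\partial_bW_b$ and the infinitesimal Lorentz transforms of $W_b$.

For a metric perturbation $h$, let $W'[h]$ and $\mathrm{Ric}'[h]$ be the linearized curvatures. The quantity $\Psi[h]=\Pi_bW'[h]$ is gauge invariant.

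### 2.2. Known results on the Teukolsky equations

Let $\mathcal O_b$ be the pair of Teukolsky operators of spin $\pm2$, in a regular frame, normalized to have principal part $\Box_{g_b}$. Then $\mathcal O_b\Psi[h]$ is a second order operator applied to $\mathrm{Ric}'[h]$ [Te]. We use the following facts.

**(K1) Local decay with loss.** For each $s$ there is $s'$ with the following property. Suppose $\mathcal O_b\Psi=F$ on $\{r\ge r_0\}$, $\Psi$ vanishes for $t\ll0$, and $F$ is supported in $r\le\varrho$. Then
$$\|\Psi\|_{H^s(r\le\varrho_0)}\le C(s,\varrho_0)\,\varrho^{s'}\|F\|_{H^{s'}},$$
in spacetime norms, locally uniformly in $b$.

This follows by Duhamel's formula from the integrable local decay of solutions with data in polynomially weighted Sobolev spaces [Mi, ST]; see also [MS]. The constants in [ST] are uniform on compact subsets of the subextremal range.

**(K2) Mode stability** [Wh, AMPW, AHW, Mi]. Let $\Psi\in H^s_{loc}(r\ge r_0)$, with $s$ large, be a mode solving $\mathcal O_b\Psi=0$. If $\sigma=0$ and $r^{-5/4}\Psi\in L^2$, then $\Psi=0$. If $\sigma\ne0$ and $r^{-1/4}\alpha\in L^2$, then $\alpha=0$.

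After separation of variables, these are the usual boundary conditions. The first excludes the branch $r^{\ell-2}$, and the second excludes the incoming branch $e^{-i\sigma r_*}/r$.

**(K3) Teukolsky–Starobinsky identities** [TP, Wa, AAB]. If $\mathrm{Ric}'[h]=0$ and $\Psi[h]$ is a mode with $\sigma\neq0$ and $\alpha=0$, then $\underline\alpha=0$.

**(K4) Wald's theorem** [Wa]; see also [AHW]. If $\mathrm{Ric}'[h]=0$ and $\Psi[h]=0$, then
$$h=\mathcal D_b(\xi,\dot b):=\mathcal L_\xi g_b+\partial_bg_b\cdot\dot b.$$
Both (K3) and (K4) are local in $(t,r)$, for $h$ regular on the spheres. This regularity excludes the NUT and acceleration parameters.

**(K5) The exact Teukolsky equations** [StW, GKS]. If $g$ is vacuum and $\theta$ is close to $\theta_b$, then
$$\big(\mathcal O_b+(g^{\mu\nu}-g_b^{\mu\nu})\partial_\mu\partial_\nu\big)\Pi_bW$$
is a smooth function of the 3-jet of $\theta-\theta_b$ that vanishes to second order.

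### 2.3. Weyl fields

Let $Q[V]$ be the Bel–Robinson tensor of a Weyl field $V$. It is symmetric, trace-free, nonnegative on future causal vectors, and comparable to $|V|^2$ on uniformly timelike ones. Its divergence is bilinear in $V$ and $\operatorname{div}V$.

Let $\xi\ne0$ be a complex covector and $V$ a complex Weyl tensor with $\xi^aV_{abcd}=0$. Then $V=0$ unless $\xi$ is null. If $\xi$ is null, each chiral part of $V$ is a multiple of the fourth power of the corresponding spinor of $\xi$. That spinor cannot be parallel to both principal spinors. Hence
$$\xi^aV_{abcd}=0,\quad\Pi_bV=0\quad\Longrightarrow\quad V=0.\tag{2.1}$$

For timelike $X$ the system $(\operatorname{div},\nabla_X)$ is a div–curl system. On a spacelike slice, with a frame whose connection form is $\omega$,
$$\|\chi\nabla V\|\lesssim\|\chi\nabla_XV\|+\|\chi\operatorname{div}V\|+\|(|\nabla\chi|+\chi|\omega|)V\|.\tag{2.2}$$

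**Lemma 2.1.** *Let $X$ be timelike and $\varphi\ge0$. Let $X,Z$, their first derivatives and the curvature be bounded. In the absence of boundary terms, every Weyl field $U$ satisfies*
$$\int\varphi\,Q[\nabla_XU](Z,Z,X,X)\ge-C\int(\varphi+|\nabla\varphi|)(|U|+|\operatorname{div}U|)(|U|+|\nabla U|).$$

*Proof.* Consider $\nabla_{EE'}U_{ABCD}\nabla_{FF'}\bar U_{A'B'C'D'}$. Modulo $\operatorname{div}U$, it is symmetric in $EABCD$ and in $F'A'B'C'D'$. Two integrations by parts exchange $EE'$ and $FF'$. Up to the stated error it may therefore be treated as totally symmetric. So the integrand can be replaced by $\varphi\,Q[\nabla_ZU](X,X,X,X)\ge0$. ∎

### 2.4. Multipliers

For a small $\delta>0$ and large $r$, let $f(r)=\delta(1-1/\log r)$. In Minkowski space put $e_4=T+\partial_r$, $e_3=T-\partial_r$ and $Q_{ij}=Q[V](e_i,e_j,T,T)$. For $Y=T+f\partial_r+K(r)e_4$,
$$Q_{abcd}\nabla^aY^bT^cT^d=\Big(\frac{f'}4+\frac{K'}2\Big)Q_{44}+\frac{f'}4Q_{33}+\Big(\frac{f+K}r-\frac{f'+K'}2\Big)Q_{34}.$$
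If $K\ge0$ and $0\le rK'\le K+\delta/4$, this is bounded below by a multiple of
$$\frac{\delta|V|^2}{r\log^2r}+K'|\alpha|^2.\tag{2.3}$$
On Kerr, with $\partial_r$ replaced by $\nabla r$, the same holds up to $O((1+K)r^{-2})|V|^2$.

## 3. Linear estimates near one black hole

### 3.1. Control by the Teukolsky scalars

The kernel $\mathfrak k_b$ of $\mathcal D_b$ has dimension 4. It consists of the time translation and of the rotations, each accompanied by the opposite rotation of $a$. By Korn's inequality, $\mathcal D_b\zeta$ controls the distance from $\zeta$ to $\mathfrak k_b$.

**Lemma 3.1.** *Let $D=[0,1]\times\{r_0\le r\le\varrho\}$ and let $s$ be large. There is a bounded linear map $h\mapsto\zeta$, from $H^{s+2}(D)$ to $H^{s+3}(D)\times\mathbb R^4$, such that*
$$\|h-\mathcal D_b\zeta\|_{H^{s+2}(D)}\lesssim\|\Psi[h]\|_{H^s(D)}+\|\mathrm{Ric}'[h]\|_{H^s(D)}.$$

*Proof.* Since (2.1) holds for complex $\xi$, the Aronszajn–Smith inequality [Sm] applies on $D$. It bounds $\|W'[h]\|_{H^s}$ by the right side plus $\|h\|_{H^{s+1}}$. The flat linearized curvature operator has closed range on $D$, with the symmetrized gradients as kernel [AH]. With Korn's inequality we get the same bound for the $H^{s+2}$ norm of $h$ modulo pure gauge.

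Thus $(\Psi,\mathrm{Ric}')$ has closed range and finite dimensional kernel on the quotient. The elements of the kernel are smooth modulo gauge, and (K4) identifies them. We take $\mathcal D_b\zeta$ to be the orthogonal projection of $h$, with $\zeta\perp\mathfrak k_b$. The constants are locally uniform in $b$ because $\dim\mathfrak k_b$ is constant. ∎

Apply (K1) to a mode cut off in an annulus outside the ergoregion, where $\mathcal O_b$ is elliptic at fixed $\sigma$. For $\varrho\ge\max(\varrho_0,4m)$ this gives
$$\|\Psi\|_{H^s(r\le\varrho_0)}\lesssim\langle\sigma\rangle^{s'+2}\big(\|\Psi\|_{L^2(\varrho\le r\le\varrho+1)}+\|\mathcal O_b\Psi\|_{H^{s'}(r\le\varrho+1)}\big).\tag{3.1}$$

**Lemma 3.2.** *For large $s$ there is $s''$ with the following property. Given $\varrho_0,\sigma_1,\epsilon>0$, there are $\varrho_1,\sigma_0,C>0$ such that:*

*(a) every mode with $|\sigma|\le\sigma_0$ satisfies*
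$$\|\Psi\|_{H^s(r\le\varrho_0)}\le\epsilon\|r^{-5/4}\Psi\|_{L^2(r\le\varrho_1)}+C\|\mathcal O_b\Psi\|_{H^{s''}(r\le\varrho_1)};$$

*(b) every mode $\Psi=\Psi[h]$ with $|\sigma|\le\sigma_1$ satisfies*
$$\|\Psi\|_{H^s(r\le\varrho_0)}\le\epsilon\|(r^{-5/4}\Psi,\,r^{-1/4}\alpha)\|_{L^2(r\le\varrho_1)}+C\|\mathrm{Ric}'[h]\|_{H^{s''}(r\le\varrho_1)}.$$

*Proof.* Take a sequence of counterexamples with left side 1 and $\varrho_1,C\to\infty$, with convergent $b$ and $\sigma$, and with $\sigma\to0$ in case (a). By (3.1) it is bounded in $H^{s+1}_{loc}$. A subsequence converges in $H^s_{loc}$ to a mode solution with finite weighted norms that is nonzero on $r\le\varrho_0$.

If the limiting frequency is zero, this contradicts (K2). Otherwise (K2) gives $\alpha=0$. By Lemma 3.1 the limit comes from a linearized vacuum solution on a slab, so (K3) gives $\underline\alpha=0$. This is again a contradiction. ∎

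### 3.2. Rays of nonpositive energy

Let $\mathcal Z$ be the set of future directed null momenta $p$ with $E=-g_b(p,T)\le0$, together with their negatives. It lies over $r\le2m$. Let $P_-$ denote a scalar, time-translation invariant pseudodifferential operator of order 0. We require that its wave front set be close to $\mathcal Z$, that it be elliptic on the part of $\mathcal Z$ under consideration, and that its kernel be supported in $r>r_0$ and very near the diagonal.

**Lemma 3.3.** *There is $s_0$ such that the following holds for all integers $j\ge s_0$. Let $H^{\mu\nu}$ be real with $\|H\|_{C^{s_0}}\le\epsilon\le1$, and let $\Psi$ vanish for $t\ll0$. Then*
$$\|P_-\Psi\|_{H^j(t\le t_1)}^2\lesssim\sum_{|\beta|\le j-1}\|\partial^\beta\mathcal O_b\Psi+H^{\mu\nu}\partial_\mu\partial_\nu\partial^\beta\Psi\|_{L^2}^2+\|\Psi\|_{H^{s_0}}^2+\epsilon\|\Psi\|_{H^j}^2.$$
*The norms on the right are taken over $\{t\le t_1+1,\ r\le4m\}$.*

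*Proof.* **Step 1: the flow.** In ingoing Kerr coordinates, with polar angle $\vartheta$ and axial angular momentum $J$, the symbol is a positive multiple of
$$\Delta\xi_r^2-2P\xi_r+\mathcal K,$$
where $\Delta=(r-r_+)(r-r_-)$, $P=(r^2+|a|^2)E-|a|J$ and $\mathcal K=\xi_\vartheta^2+(|a|E\sin\vartheta-J/\sin\vartheta)^2$. The quantities $E,J,\mathcal K$ are conserved, and $\dot r^2$ is a positive multiple of $P^2-\Delta\mathcal K$.

A future directed ray in $r>r_+$ has $P>0$. If $E\le0$, then $\mathcal K>0$ and $P$ is nonincreasing in $r$. So $P^2-\Delta\mathcal K$ is strictly decreasing along the range of the ray. The ray has one simple turning point, and in the past $r\to r_+$ and $\xi_r\to\infty$. A ray in $r\le r_+$ either comes from $r>r_+$ or has this same past behavior.

Thus all of $\mathcal Z$ flows backward, within $r\le2m$, to the conormal bundle of $\{r=r_+\}$. There $\dot\xi_r=-\Delta'\xi_r^2+4rE\xi_r$, with $\Delta'(r_+)>0$. Hence $|\xi_r|$ decreases and $(E^2+\mathcal K)/\xi_r^2$ increases exponentially in $t$. Modulo time translations, this conormal bundle is a radial source.

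**Step 2: the case $H=0$.** We apply the high regularity radial estimate, real principal type propagation and elliptic regularity, as in [V, Section 2]. Their proofs use scalar commutants. They are valid for systems with scalar principal part once $s_0$ exceeds a threshold fixed by the first order terms.

We take the commutants translation invariant and multiply them by decreasing cutoffs in $t$. Since $t$ increases along the flow, the additional terms have the sign of the main term. Iterating with slightly larger supports lowers the remainder to $H^{s_0}$.

**Step 3: general $H$.** Step 2 uses finitely many pairings $\operatorname{Im}\langle\partial^\beta\mathcal O_b\Psi,B\partial^\beta\Psi\rangle$. Here $|\beta|\le j-1$, and $B$ is scalar, self-adjoint and of order at most 1. Since $H$ is real, $(H\partial^2)^*B-BH\partial^2$ maps $H^1$ to $H^{-1}$ with norm $O(\epsilon)$. So adding $H\partial^2\partial^\beta\Psi$ in each pairing costs $O(\epsilon)\|\Psi\|_{H^j}^2$. The remaining uses of the equation are at the level $H^{j-2}$ and cost no more. ∎

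### 3.3. A flux inequality without a bulk term

Let $\chi_-(r)$ rise from 0 to 1 inside $(r_0,r_+)$. Let $\chi_1(r)$ rise from 0 to 1 on $[3\varrho,4\varrho]$, with $\varrho$ large. Let $\psi(t)$ fall from 1 to 0 on a unit interval. Put
$$\phi=\psi\chi_-(1-\chi_1),\qquad\nu=\psi\chi_-'+|\psi'|\chi_-(1-\chi_1).$$

**Lemma 3.4.** *Let $g$ be vacuum and $C^{s_0}$-close to Kerr near $\operatorname{supp}\phi$, with $|\partial_tg|_{s_0}\le\eta(t)$. Let $v$ be a symmetric tensor vanishing for $t\ll0$. Let $V=W'[v]$ and $F=\mathrm{Ric}'[v]$ be the linearizations at $g$. Then, for every $\epsilon>0$,*
$$c\int\nu|V|^2\le\int\psi\chi_1'\Big(Q[V](\nabla r,T,T,T)+\epsilon|V|^2\Big)+C_\epsilon\,\mathrm{Err},$$
$$\mathrm{Err}=\|v\|_{H^1(U)}^2+\|P_-\Pi_bV\|_{L^2}^2+\|F\|_{L^2}^2+\int(|F|_1+\eta|v|_2)|v|_2.$$
*Here $U$ is any fixed neighborhood of $\operatorname{supp}\nabla\phi$, and the other terms of $\mathrm{Err}$ are taken near $\operatorname{supp}\phi$. The constant $c>0$ is independent of $\varrho$ and of the cutoffs. For $g=g_b$ the same holds for modes, with $\psi=1$.*

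The lower order term $\|v\|_{H^1(U)}$ is not integrated in time over the trapped region. This is the purpose of the lemma.

*Proof.* **Step 1: Gårding's inequality.** Let $\operatorname{div}_e$ be the Euclidean divergence of the chart. On covectors, $\xi\mapsto\operatorname{div}_e\mathcal L_\xi g$ is elliptic, and its principal part has constant coefficients. Using a parametrix with small kernel support, we add a pure gauge term to $v$ so that $\operatorname{div}_ev$ is of order zero in the original $v$. This leaves $F$ unchanged and changes $V$ by lower order terms.

The system $(W',\mathrm{Ric}',\operatorname{div}_e)$ is elliptic. Consider a quadratic form in $\partial^2v$ with a weight $\chi^2$ supported in $U$. Suppose that its principal symbol is nonnegative on the kernel of the symbol of $\mathrm{Ric}'$. Adding $\epsilon|V|^2+C_\epsilon(|F|^2+|\partial\operatorname{div}_ev|^2)$ makes the symbol positive definite. By Gårding's inequality, the form is bounded below by
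$$-\epsilon\|\chi V\|^2-C_\epsilon\big(\|F\|^2+\|v\|_{H^1(U)}^2\big).\tag{3.2}$$

**Step 2: the canonical current.** The linearized Einstein operator $\mathcal G$ at a vacuum metric is formally self-adjoint. So there is a bilinear first order current $\Omega$ with
$$\operatorname{div}\Omega(u,u')=\langle\mathcal Gu,u'\rangle-\langle u,\mathcal Gu'\rangle.$$
Take $u=\partial_tv$ and $u'=\partial_t^2v$. The coefficients of $[\mathcal G,\partial_t]$ are $O(\eta)$. After one integration by parts,
$$\Big|\int\Omega(\partial_tv,\partial_t^2v)\cdot\nabla\phi\Big|\lesssim\int(|F|_1+\eta|v|_2)|v|_2.$$

The kernel of the symbol of $\mathrm{Ric}'$ at $\xi$ consists of pure gauge tensors and, for null $\xi$, of the two transverse traceless polarizations. On this kernel, the symbols of $\Omega(\partial_tv,\partial_t^2v)$ and of $Q[V](\cdot,T,T,T)$ are both fixed nonzero multiples of $\xi(T)^3|\hat v^{TT}|^2\xi$. Apply (3.2), with both signs, to their normalized difference on each of the three parts of $\nabla\phi$. We obtain
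$$\Big|\int Q[V](\nabla\phi,T,T,T)\Big|\le\epsilon\int(\nu+\psi\chi_1')|V|^2+C_\epsilon\,\mathrm{Err}.$$

**Step 3: positivity.** Apart from $-\psi\chi_1'\nabla r$, the vector $\nabla\phi$ consists of two future timelike pieces of total size comparable to $\nu$. Let $n$ be the direction of either piece. At a future null momentum $p$, the symbol of $Q[V](n,T,T,T)$ is a positive multiple of $(E/|p|)^3|V|^2$. It is uniformly positive outside a neighborhood of $\mathcal Z$. Inside that neighborhood, $P_-\Pi_bV$ controls $V$ by (2.1).

Hence (3.2) applies to $Q[V](n,T,T,T)+C|P_-\Pi_bV|^2-2c|V|^2$. Combining this with Step 2 concludes the proof of Lemma 3.4. ∎

### 3.4. The flux into a Kerr black hole

Let $u$ be a mode perturbation of $\theta_b$ with $\sigma\ne0$. Let $\dot\omega$, $V$ and $F$ be the induced perturbations of $\omega$, $W$ and $\mathrm{Ric}$. Let $\chi_\rho$ rise from 0 to 1 on $[\rho,2\rho]$. Given a radius $\rho_0$, a function $K(r)$ and an integer $s_1$, define
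$$\Phi_K[V]=\int\chi_\rho'\,Q[V]\big(\nabla r,\ T+f\nabla r+K(T+\nabla r),\ T,\ T\big),$$
$$\mathbf M[V]=\int_{r\ge2\rho_0}\frac{(1-\chi_\rho)|V|^2}{r\log^2r},\qquad\mathfrak E=\rho^{10}\|F\|_{H^{s_1}(r\le3\rho)}\|u\|_{H^{s_1+2}(r\le3\rho)},$$
$$\mathfrak g(r)=\|u\|_{H^{s_1}(r\le7\rho_0)}+\int_{\rho_0}^r\Big(\|\dot\omega\|_{r'}+\frac{\|u\|_{r'}}{r'}\Big)dr'.$$
Here $\|\cdot\|_r$ is the $L^2$ norm in time and angles at radius $r$, for the measure of the unit sphere.

**Proposition 3.5.** *Given $\delta$, there are $\rho_0$, $s_1$ and a function $K$ as in Section 2.4, constant for large $r$, with the following property. For every $k\ge2$ there is $\lambda>0$ such that, for all large $\rho$, every $u$ admits a field $V'$ with*
$$\Pi_bV'=\Pi_bV,\qquad\|V-V'\|_r\lesssim r^{-3}\mathfrak g(r),$$
$$\Phi_0[V']+\lambda\sigma^{2k-2}\Phi_K[V']\ge c\,\mathbf M[V']-C\langle\sigma\rangle^{2k}\mathfrak E.$$

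It is essential that $K$ does not depend on $k$.

*Proof.* **Step 1: gauge on $r\le7\rho_0$.** Let $h$ be the metric perturbation. Fix a large $s\ge s_0$ and set
$$e=\|\Psi[h]\|_{H^s(r\le7\rho_0)}+\|F\|_{H^s(r\le7\rho_0)}.$$
Let $\zeta_{t'}$ be given by Lemma 3.1 on the slab centered at $t'$. Then $\zeta=\int\chi(t-t')\zeta_{t'}\,dt'$, with $\chi$ a narrow bump function of integral one, is a mode.

On overlaps, $\zeta_{t'}-\zeta_{t''}\in\mathfrak k_b+O(e)$. Hence
$$\int\chi'(t-t')\zeta_{t'}\,dt'=\mathfrak z(t)+O(e),$$
where $\mathfrak z$ is a $\mathfrak k_b$-valued mode. This integral accounts for all the terms in which $\partial_t$ falls on $\chi$. Adding $\mathfrak z/(i\sigma)$ to $\zeta$ cancels $\mathfrak z$ in these terms, and does not affect the Weyl tensor.

We obtain modes $(\xi,\dot b)$ such that $v=h-\mathcal L_\xi g_b-\partial_bg_b\cdot\dot b$ satisfies
$$\|v\|_{H^{s+2}(r\le7\rho_0)}+|\sigma\dot b|\lesssim e.\tag{3.3}$$
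We rotate the frame to the Gram–Schmidt one.

If $|\sigma|\ge1$, we may take $\dot b=0$. In that case we also impose $\operatorname{div}_ev=O(v)$, by making $v$ orthogonal to all pure gauge modes with zero boundary values. This is a Dirichlet problem, coercive by Korn's inequality.

**Step 2: gauge on $r\ge5\rho_0$.** We keep this gauge for $r\le5\rho_0$. Beyond, we continue the translation $\xi$ and the frame rotation $\Lambda$ by the linear ODEs that make the $\partial_r$-components of the new perturbations $u',\dot\omega'$ vanish. The $\mathfrak k_b$-valued term has no such components and is left as it is. Let $V'$ be the resulting Weyl perturbation.

Apart from that term, $|\Lambda|+|\xi|/r+|\dot b|\lesssim\mathfrak g(r)$ in the norm $\|\cdot\|_r$. This gives the first two claims.

Let $\Gamma=|\dot\omega'|+|u'|/r+|\sigma\dot b|$ and $\Gamma_0=\|\Gamma\|_{5\rho_0}$. The linearized structure equations, contracted with $\partial_r$, and the Bianchi identity give
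$$\|\Gamma\|_r\lesssim\Gamma_0+\int_{5\rho_0}^r\|(V',F)\|_{r'}dr',\qquad|\operatorname{div}V'|\lesssim r^{-3}\Gamma+|F|_1.$$
If $K\le r^{1/2}$, Cauchy–Schwarz then yields
$$\int_{r\ge5\rho_0}(1-\chi_\rho)(1+K)|\operatorname{div}V'||V'|\lesssim\rho_0^{-1/3}\big(\mathbf M[V']+\Gamma_0^2\big)+\mathfrak E.\tag{3.4}$$

**Step 3: the identity.** Let $K$ vanish for $r\le6\rho_0$, equal a small multiple of $r^{1/2}$ on $[7\rho_0,\varrho_1]$, and be constant for $r\ge2\varrho_1$. The radius $\varrho_1$ is chosen in Step 5. Let $\chi_0$ rise inside $(\rho_0,2\rho_0)$ and $\chi_1$ on $[3\rho_0,4\rho_0]$. Integrate the divergence of
$$(1-\chi_\rho)\,Q[V']\big(\cdot,\ \chi_1T+\chi_0f\nabla r+K(T+\nabla r),\ T,\ T\big).$$
For large $\rho_0$, (2.3) and (3.4) give
$$\Phi_K[V']\ge c\,\mathbf M[V']+c\int_{r\le2\rho_0}\chi_0|V'|^2+c\int_{7\rho_0\le r\le\varrho_1}r^{-1/2}|\alpha|^2+\mathcal B-C\Gamma_0^2-C\mathfrak E,\tag{3.5}$$
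where
$$\mathcal B=\int\chi_1'Q[V'](\nabla r,T,T,T)+\int\chi_0'fQ[V'](\nabla r,\nabla r,T,T)-C\int_{r\le5\rho_0}\chi_0\big(|v|_1^2+|\sigma\dot b|^2\big).$$
The constants do not depend on $\varrho_1$. The same holds for $K=0$, without the $\alpha$ term.

**Step 4: high frequencies.** Choose nested radial sets $J_0\Subset J_1\Subset\dots\Subset J_{l_*+1}$. Each is the union of an interval in $(r_0,r_+)$ and an interval between $[2\rho_0,6\rho_0]$ and $(\rho_0,7\rho_0)$. For each $l$, choose $\chi_-$ and $\chi_0$ so that $\chi_-'+\chi_0>0$ on $\bar J_l$ and the supports of $\chi_-'$ and $\chi_0'$ lie in $J_{l+1}$.

Bound the first term of $\mathcal B$ by Lemma 3.4. Bound the second by Lemma 2.1 with $U=V'/(-i\sigma)$, using $|\chi_0'|+|\chi_0''|\lesssim\chi_0^{1/2}$. The trace inequality gives $\Gamma_0^2\lesssim\|v\|_{H^2(J_0)}\|v\|_{H^1(J_0)}$. With the elliptic estimate in the gauge of Step 1, we get
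$$c_l\big(\mathbf M[V']+\|v\|_{H^2(J_l)}^2\big)\le\Phi_K[V']+C_l\big(\sigma^{-2}\|v\|_{H^2(J_{l+1})}^2+\|P_-\Psi\|_{L^2}^2+\mathfrak E\big).$$
Multiply by $|\sigma|^{-l}$ and sum over $l\le l_*$. For large $|\sigma|$ every term in $v$ on the right is absorbed except the last, which is $O(|\sigma|^{-l_*}e^2)$.

By Lemma 3.3 with $H=0$ and $j\ge l_*$, we also have $\|P_-\Psi\|_{L^2}^2\lesssim|\sigma|^{-l_*}e^2+\mathfrak E$. By (3.1), $e^2\lesssim|\sigma|^{2s'+4}\mathbf M[V']+\mathfrak E$. Take $l_*>2s'+4$, and $s_1$ large accordingly. We conclude that there is $\sigma_1$, independent of $\varrho_1$, such that
$$\Phi_0[V'],\ \Phi_K[V']\ \ge\ c\,\mathbf M[V']-C\mathfrak E\qquad\text{for }|\sigma|\ge\sigma_1.$$

**Step 5: bounded frequencies.** For $|\sigma|\le\sigma_1$, (3.3) gives $|\mathcal B|+\Gamma_0^2\lesssim e^2$. Apply Lemma 3.2 with $\varrho_0=7\rho_0$ and small $\epsilon$. This fixes $\varrho_1$ and $\sigma_0$. Part (b) and (3.5) give
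$$\Phi_K[V']\ge c\,(\mathbf M[V']+e^2)-C\mathfrak E.$$
Part (a) gives the same bound for $\Phi_0$ when $|\sigma|\le\sigma_0$. For $\sigma_0\le|\sigma|\le\sigma_1$ we have $\Phi_0[V']\ge-C(e^2+\mathfrak E)$. Taking $\lambda$ to be a large multiple of $\sigma_0^{2-2k}$ concludes the proof of Proposition 3.5. ∎

## 4. Geometric set-up and bootstrap assumptions

### 4.1. Choices of constants

The constants are chosen in the following order.

1. $\delta$ is small in terms of $c_0$ and of the constant $c$ in Lemma 3.4. Proposition 3.5 then gives $\rho_0,K,s_1$.
2. $k$ is large in terms of $\sup K$ and $c_0$. Then $s\ge s_1+20$ is large, and $n$ exceeds $s_0$ and every Sobolev order that occurs in Section 6.
3. $0<\kappa\ll\beta_1\ll\beta_2\ll1$ depend on $s$.
4. $k_L$ is large in terms of $n/\kappa$, and $k_*=k_L+30$.
5. A radius $\rho_L\ge\rho_0$ is large in terms of $k_L$, and $R\ge10\rho_L$ is large.
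6. $\tau_0$ is large in terms of all of these.

Implicit constants never depend on $\tau_0$ or on the bootstrap time $\tau_*$. We put $\eta=\tau^{-17/8}$. The index of the hole is suppressed, and sums over holes are understood.

### 4.2. The spacetime $\mathcal M(\tau_*)$

**Near charts.** On $r_0\le r\le R+5$ we use a chart in which $g=g_{b(t)}+h$. For $t\le\tau_0+10$ it comes from local existence in the wave map gauge relative to $g_{b_i}$. There $b=b_i$ and $|h|_{k_L+10}\lesssim\tau_0^{-11/4}$. Lemma 4.2 continues it one unit of time at a time, without changing its past.

**Radial extension.** Let $Z=\partial_t+\frac12\partial_r$. Extend $b$ as $b(t-q(r))$, where $q=0$ for $r\le R$ and $q'=2$ for $r\ge R+1$, with $b=b_i$ at early times. Let $\theta^\circ,\omega^\circ,W^\circ$ be the Kerr values at this $b$. Put
$$\check\theta=\theta-\theta^\circ,\qquad\check\omega=\omega-\omega^\circ,\qquad\Psi=\Pi_bW.$$
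We keep the near chart on $r\le R$. We extend the chart and the frame outward by prescribing
$$\check\theta(Z)=0,\qquad\check\omega(Z)=0\qquad\text{for }r\ge R+1.$$
On $[R,R+1]$ we interpolate the prescribed values of $\theta(Z),\omega(Z)$ with those of the near chart. This is an ODE in the frame bundle along the integral curves of $Z$.

Curves that start on $\Sigma$ take their initial frame from $\gamma$ with the Kerr lapse and shift. Since $Z$ is future timelike, the construction at a point uses only its past. We use this chart out to $r\approx4c_0t$.

**Gaussian region.** We follow the normal geodesics from the points of $\Sigma$ at hyperbolic distance at least $c_0$ from all $y_i$.

**Global objects.** In the Gaussian region, $\tau$ is $\tau_0$ plus proper time and $X=\partial_\tau$. In a radial chart,
$$\tau=\sqrt{t^2-r^2},\qquad X=(te_0+x^ie_i)/\tau.$$
We interpolate between the two definitions on $2c_0\le r/t\le3c_0$. Outside the radial charts the weight $r$ is taken comparable to $\tau$. Let $\hat R$ be the vector field whose frame components are those of the Kerr gradient of $r$.

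Let $\chi_{out}(r/t)$ fall from 1 to 0 on $[c_0/2,c_0]$. Define $w=W-\sum\chi_{out}W^\circ$, and
$$\mathfrak D(\tau)=\|\nabla w\|_{L^2(\Sigma_\tau)}+\tau^{-1}\|w\|_{L^2(\Sigma_\tau)},\qquad N_j(\tau)=1+\sup_{\tau'\le\tau}\|\nabla^{\le j}W\|_{L^2(\Sigma_{\tau'})}^2.$$
In the Gaussian region, tensors are measured relative to $X$ and $|\cdot|_j$ uses covariant derivatives. In the radial charts, the two versions of $|\cdot|_j$ and $|\cdot|_j^*$ are equivalent for $j\le n$, by Lemma 4.1.

**Bootstrap assumptions.** On $\mathcal M(\tau_*)=\{\tau\le\tau_*\}$ we assume
$$|w|_n\le\eta,\qquad|h|_{n+5}+|b'|_{n+5}\le\eta,\qquad|\check\theta|_n+|\check\omega|_n\le\tau^{-1/16},\tag{BA1}$$
$$\mathfrak D(\tau)\le\tau^{-11/5},\tag{BA2}$$
$$N_{k_L}(\tau)\le\tau^2.\tag{BA3}$$
By (1.1) and local existence, these hold for $\tau\le\tau_0+20$. On that interval $\mathfrak D\lesssim\tau_0^{-9/4}$ and $N_{k_L}\lesssim1$.

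### 4.3. Control of the charts

Define
$$\Gamma_j=|\check\omega|_j+r^{-1}|\check\theta|_j+|b'|_j,\qquad\Gamma_j^*=|\check\omega|_j^*+r^{-1}|\check\theta|_j^*+|b'|_j.$$
On $\Sigma$, (1.1) gives $r^{-1}\Gamma_j+\Gamma_j^*\lesssim\tau_0^{-11/4}$.

**Lemma 4.1.** *Let $j\le n$. Along the integral curves of $Z$, starting from $r=R+1$ or from $\Sigma$,*
$$\Gamma_j\lesssim\Gamma_j(\mathrm{start})+\int|W-W^\circ|_j\,dr,\qquad\Gamma_j^*\lesssim\Gamma_j^*(\mathrm{start})+\int|W-W^\circ|_j^*\,dr,\tag{4.1}$$
*with constants independent of $R$. In particular $\Gamma_n\lesssim r\eta$. The field $\operatorname{div}w$ is supported in the radial charts, and*
$$|\operatorname{div}w|\lesssim r^{-3}\Gamma_0+\tau^{-4},\qquad|\operatorname{div}w|_j^*\lesssim r^{-3}\Gamma_j^*+\tau^{-5}.\tag{4.2}$$
*Moreover,*
$$\nabla X=\tau^{-1}(g+X\otimes X)+O(r^{-2}+\tau^{-9/8}),\qquad\nabla\tau=-X+O(r^{-1}+\tau^{-1/8}).\tag{4.3}$$

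*Proof.* Subtract the structure equations of Kerr from those of $g$ and contract with $Z$. This gives
$$\mathcal L_Z\check\theta=O(1)\check\omega+O(r^{-2})\check\theta+O(r^{-1})b',$$
$$\mathcal L_Z\check\omega=O(1)(W-W^\circ)(1+\check\theta)+O(r^{-2})\check\omega+O(r^{-3})\check\theta+O(r^{-2})b'.$$
The fields $\partial_t$, $\partial_r$ and the rotations commute with $Z$. The weights $r^{-1}$ attached to angular directions decrease along $Z$, and $Zb=0$. Gronwall's inequality gives (4.1). Comparing $\operatorname{div}W^\circ$ with the Bianchi identity of Kerr gives (4.2).

In a radial chart, (4.3) follows by direct computation from $\Gamma_0\lesssim r\eta$. In the Gaussian region $|W|_n\lesssim\eta$, so the Riccati equation gives $|\Theta-\gamma/\tau|_n\lesssim\tau^{-9/8}$.

In the overlap, let $U^\mu$ be the frame components of the velocity of a Gaussian geodesic. Then $\dot U^\mu=O(\tau^{-9/8})$ and $\dot x^\mu=U^\mu+O(\tau^{-1/8})$. Therefore
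$$x^\mu=\tau U^\mu+O(\tau^{7/8}),\qquad U^\mu(\tau')-U^\mu(\tau)=O(\tau^{-1/8})\quad\text{for }\tau'\ge\tau.\tag{4.4}$$
So the two definitions of $X$ and of $\log\tau$ differ by $O(\tau^{-1/8})$, and (4.3) survives the interpolation. ∎

By (4.4) and the Jacobi equation, the transition from Gaussian labels to $x/t$ stays $C^1$-close to its initial value. Thus the pieces glue to a globally hyperbolic development of $\Sigma$, which embeds in the maximal one. The slices are uniformly bi-Lipschitz to $\tau\mathbb H^3$ minus $N$ balls. In particular
$$\|w\|_{L^6(\Sigma_\tau)}+\|w/r\|_{L^2(\Sigma_\tau)}\lesssim\mathfrak D(\tau).\tag{4.5}$$

Define, using only times later than $\tau_0$,
$$d(t)=\|\Psi\|_{H^s([t-7,\,t-1]\times\{r\le R+100\})}+\eta^2+\tau_0^{-11/4}\mathbf 1_{t\le\tau_0+20}.$$

**Lemma 4.2.** *Suppose the bootstrap assumptions hold up to a time $p\in\tau_0+10+\mathbb N$. Then the near chart continues to $\tau\le p+1$, with*
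$$|h|_{s-10}+|b'|_{k_L+2}\lesssim d(t).\tag{4.6}$$
*For $j\le k_L$ and sets $U\Subset U'$ of unit size,*
$$\|h\|_{H^{j+2}(U)}\lesssim1+\|\nabla^{\le j}W\|_{L^2(U')},\qquad\|h\|_{H^{j+2}(p\le\tau\le p+1)}^2\lesssim N_j(p).\tag{4.7}$$

*Proof.* **Step 1: a local chart.** Let $D_p=[p-4,p-3]\times\{r_0\le r\le R+100\}$ and $d_p=\|\Psi\|_{H^s(D_p)}+\eta^2$. On $D_p$ the tensor $g-g_{b(p-4)}$ is $O(\eta)$. Its linearized Ricci tensor is $O(\eta^2)$, and its Teukolsky scalars equal $\Psi+O(\eta^2)$. By Lemma 3.1, an $O(\eta)$ change of chart gives $g=g_{b_p}+O(d_p)$ in $H^s$.

By Cauchy stability from the middle slice, this chart extends with the same bound to a neighborhood of $[p-2,p+4]\times\{r_0\le r\le R+5\}$. Here we use that the hypersurfaces $r=\mathrm{const}$ are spacelike near $r_0$.

**Step 2: elliptic gauge.** Let $\mathcal S\xi=\mathcal L_\xi g_{b_p}$, acting on covectors, and let $\mathcal S^\dagger$ be its Euclidean adjoint. The Dirichlet problem for $\mathcal S^\dagger\mathcal S$ is invertible on a smooth domain, by Korn's inequality. By the implicit function theorem, a further $O(d_p)$ change gives a chart $\varphi_p$ in which
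$$g=g_{b_p}+h_p,\qquad\mathcal S^\dagger h_p=0,\qquad\|h_p\|_{H^{s-4}}\lesssim d_p.$$
The lowered Riemann tensor is semilinear in the metric, and together with $\mathcal S^\dagger$ it forms an elliptic system. Interior estimates, Moser's inequalities and induction on $j$ show that $h_p$ is smooth and satisfies the first bound in (4.7). The second follows from the local energy estimate for the differentiated Bianchi equations, which is linear in the top norm because $W$ is bounded.

**Step 3: patching.** The map $\varphi_{p-1}^{-1}\varphi_p=\mathrm{id}+\xi$ is an approximate isometry that starts $O(\eta)$-close to the identity. The transformation law of the Christoffel symbols keeps it so. It also bounds $\xi$ locally in $H^{j+3}$ by $h_{p-1},h_p$ in $H^{j+2}$.

We have $\mathcal D(\xi,b_{p-1}-b_p)=O(d_{p-1}+d_p)$. So we can compose $\varphi_p$ with a time translation and a rotation, rotating $b_p$ accordingly, to get
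$$(\xi,\ b_p-b_{p-1})=O(d_{p-1}+d_p).$$
Let $\chi(t)$ rise on $[p+\frac14,p+\frac34]$. Continue the chart as $\varphi_{p-1}\circ(\mathrm{id}+\chi\xi)$ and the parameter as $b_{p-1}+\chi(b_p-b_{p-1})$. At the first step, $\varphi_{p-1}$ is the initial chart. The bounds (4.6) and (4.7) follow. ∎

### 4.4. Interpolated estimates

By (BA3), $|\nabla^jW|\lesssim\tau$ for $j\le k_L-10$. On unit cells of a radial chart, the Gagliardo–Nirenberg inequalities give
$$|W-W^\circ|_j\lesssim\tau+(r^{-2}+r\eta)\Gamma_{j-1},\qquad|(W-W^\circ)\check\theta|_j\lesssim|W-W^\circ|_j+r\eta\,\Gamma_j.$$
The coefficient $r^{-2}+r\eta$ has small integral along $Z$. By (4.7) and induction on $j$ in the transport equations, $\Gamma_j\lesssim\tau^2$.

So all quantities above are $O(\tau^5)$ up to order $k_L-10$, pointwise and in $L^2(\Sigma_\tau)$. By the choice of $k_L$, each such quantity $u$, and each of its first derivatives, satisfies
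$$\sup_{\rm cell}|u|_{n+5}\lesssim\tau^\kappa\|u\|_{L^2(\rm cell)}+\tau^{-100}.\tag{4.8}$$
The corresponding $L^2$ inequality holds globally, with any slowly varying weight.

From (4.5), (BA2) and (4.8) we get $|w|_n\lesssim\tau^{-11/5+\kappa}$. Then (4.6), (4.8) and (4.1) give
$$|w|_n+|h|_{n+5}+|b'|_{n+5}+r^{-1}\Gamma_n\lesssim\tau^{-11/5+2\kappa}.\tag{4.9}$$
This improves (BA1).

### 4.5. Energy currents away from the holes

Let $V_j=X^{a_1}\cdots X^{a_j}\nabla_{a_1}\cdots\nabla_{a_j}w$. Only one derivative of $X$ appears in $\operatorname{div}V_j$. By (4.3),
$$\operatorname{div}V_j=\frac j\tau X\cdot V_j+S_j.\tag{4.10}$$
Here $S_0=\operatorname{div}w$, and for $1\le j\le n$,
$$|S_j|\lesssim(r^{-2}+\tau^{-9/8})|w|_j^*+|\operatorname{div}w|_j^*.$$
Set
$$Y_K=X+\sum\chi_{out}\big(f\hat R+K(X+\hat R)\big),\qquad\mathfrak m=\frac1\tau+\frac1{r\log^2r}.$$

The divergence of $\tau^\mu Q[V_j](\cdot,Y_K,X,X)$, divided by $\tau^\mu$, has three main contributions.

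- The weight and (4.10) give $(2j-\mu)\tau^{-1}Q(X,Y_K,X,X)$.
- The expansion of $X$ gives $3\tau^{-1}Q(X,X,X,X)$.
- The rest of $Y_K$ gives (2.3), up to $O((\delta+\sup K)/(c_0\tau))|V_j|^2$.

Hence, for large $r$,
$$\operatorname{div}\big(\tau^\mu Q[V_j](\cdot,Y_K,X,X)\big)\ge\tau^\mu\big(c\,\mathfrak m|V_j|^2-C|S_j||V_j|\big)\tag{4.11}$$
in each of the following cases:
$$K=0\ \text{ and }\ \mu\le2j+\tfrac52;\qquad\qquad j=k\ \text{ and }\ \mu=\tfrac92.$$
The first case uses the smallness of $\delta$, and the second the size of $k$. By finite speed of propagation there are no boundary terms at the infinity of $\mathbb H^3$.

## 5. Top order estimates

**Theorem 5.1.** *Under the bootstrap assumptions, $N_{k_L}(\tau_*)\lesssim\tau_*$.*

*Proof.* **Step 1: set-up.** Choose intervals $I_0\Supset I_1\Supset\dots\Supset I_{k_L}$ in $(r_0,r_+)$ and radii $\rho_L<\rho^{(0)}<\dots<\rho^{(k_L)}<2\rho_L$. Put
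$$B_j=\int_{\mathcal M(\tau_*)}\big(\mathbf 1_{r\in I_j}+\mathfrak m\mathbf 1_{r\ge\rho^{(j)}}\big)|\nabla^{\le j}W|^2.$$
We prove $N_j(\tau_*)+B_j\lesssim\tau_*$ by induction on $j$. Call a quantity *acceptable* if it is $O(\tau_*+\tau_0^{-1/8}N_j(\tau_*))$.

At level $j$, choose $\chi_-$ with $\chi_-'$ positive on $\bar I_j$ and supported in $I_{j-1}$. Let $\chi_0$ rise inside $(\rho^{(j-1)},\rho^{(j)})$ and $\chi_1$ on $[3\rho_L,4\rho_L]$. Let $\psi$ fall on $[t_1,t_1+1]$, where $t_1\le\tau_*-10$.

By (4.7) and the induction hypothesis, the following are acceptable:

- $\|h\|_{H^{j+1}}^2$ near $\operatorname{supp}\nabla\phi$ and near $\operatorname{supp}\chi_0\cap\{r\le4\rho_L\}$;
- $\int\tau^{-9/8}|h|_{j+2}^2$;
- all terms produced by a cutoff at the initial time.

For $j\le s_0$, every term supported in $r\le4\rho_L$ is $O(\tau_*)$ by (BA1). Then only Step 4 is needed. So assume $j>s_0$.

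**Step 2: nonpositive energies.** Use a partition of unity in $t$ with pieces of length $t^{3/4}$. On each piece freeze a value $b_0$ of $b$, so that $|g-g_{b_0}|_n\lesssim t^{-11/8}$. Apply Lemma 3.3 to the localized $\Pi_{b_0}W$, with $H=g^{-1}-g_{b_0}^{-1}$.

By (K5) and Moser's inequalities, the source has squared norm $O(t^{-11/4}N_j)$ per unit time. The partition of unity contributes $O(t^{-3/2}N_j)$, and the last term of Lemma 3.3 contributes $O(t^{-11/8}N_j)$. Summing, $\|P_-\Psi\|_{H^j(t\le t_1+2)}^2$ is acceptable.

**Step 3: the flux.** Apply Lemma 3.4 to $v=\partial_t^jg$. Differentiating $\mathrm{Ric}(g)=0$ and using Moser's inequalities, we have on unit slabs
$$\|F\|_{H^1}+\|V-\partial_t^jW\|_{L^2}+\|\Pi_bV-\partial_t^j\Psi\|_{L^2}\lesssim\eta N_j^{1/2}.$$
So, up to acceptable terms,
$$c\int\nu|\partial_t^jW|^2\le\int\psi\chi_1'\Big(Q[\partial_t^jW](\nabla r,T,T,T)+\epsilon|\partial_t^jW|^2\Big).\tag{5.1}$$
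Replacing $\psi(t)$ by $\psi(\tau)$ costs $O(N_j/t_1)$, which is acceptable.

**Step 4: the far region.** Form $V_j$ from $W$ instead of $w$. Then (4.10) holds, and by Gagliardo–Nirenberg on unit cells,
$$\|S_j\|_{L^2}\lesssim(r^{-2}+\tau^{-9/8})\|\nabla^{\le j}W\|_{L^2}.$$
Applying (2.2) $j$ times gives, for the weights $\chi$ that occur below,
$$\|\chi\nabla^jW\|\lesssim\|\chi V_j\|+\|(\chi+|\nabla\chi|)\nabla^{\le j-1}W\|.\tag{5.2}$$

Integrate the divergence of $\psi(\tau)Q[V_j](\cdot,\chi_1X+\chi_0\chi_{out}f\hat R,X,X)$. Use (4.11) with $\mu=0$, and use (2.3) where $\chi_1<1$. Bound the term containing $\chi_0'$ by Lemma 2.1 with $U=V_{j-1}$. By (5.2), the source is absorbed once $\rho_L$ and $\tau_0$ are large. Up to acceptable terms, and small multiples of $\int|\psi'|\chi_0|\nabla^jW|^2$, we obtain
$$\int|\psi'|(c\chi_1-C\delta\chi_0)|V_j|^2+c'\int\psi\chi_0\mathfrak m|V_j|^2+\int\psi\chi_1'Q[V_j](\nabla r,X,X,X)\le0.\tag{5.3}$$

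On $\rho_L\le r\le4\rho_L$ we have $X=T+O(\rho_L^{-1})$, and $V_j=\partial_t^jW+O(\rho_L^{-1})\nabla^jW$ up to lower order terms. So the fluxes in (5.1) and (5.3) differ by $O(\rho_L^{-2})|\nabla^jW|^2$. This and the $\epsilon$ term are absorbed by the $\mathfrak m$ term.

We add (5.1) and (5.3) and use the smallness of $\delta$. We find that
$$\int\nu|\partial_t^jW|^2+\int\chi_0\big(|\psi'|+\psi\mathfrak m\big)|\nabla^jW|^2$$
is acceptable.

**Step 5: all derivatives.** Null covectors with $\xi(T)=0$ belong to $\mathcal Z$. So, by (2.1), the Bianchi equations together with $\partial_t^j$ and $P_-\Pi_b$ form an elliptic system. By Steps 2 and 4, $\int\nu|\nabla^jW|^2$ is acceptable.

We now control $\nabla^jW$ on every unit slab with $t_1\le\tau_*-10$, outside a fixed radius smaller than $r_+$. The domain of dependence of such a slab contains the whole of $\Sigma_\tau$ after a bounded time. By the local energy estimate, $N_j(\tau_*)+B_j$ is acceptable. Absorbing $\tau_0^{-1/8}N_j(\tau_*)$ concludes the proof of Theorem 5.1. ∎

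## 6. Decay estimates

**Theorem 6.1.** *Under the bootstrap assumptions, $\mathfrak D(\tau_*)\le\frac12\tau_*^{-11/5}$.*

We may assume $\tau_*\ge\tau_0+20$. Put
$$\rho=\tau_*^{\beta_1},\qquad L=\tau_*^{\beta_2},\qquad\tau_1=\max(\tau_0,\tau_*^{1/2}),\qquad\mathfrak B=\tau_*^{1/40}.$$
We write $\preceq$ for an inequality up to a factor $\tau_*^{C\kappa}$, with $C$ absolute.

By (BA2) if $\tau_1>\tau_0$, and by the initial bounds if $\tau_1=\tau_0$,
$$\mathfrak D(\tau)\lesssim\tau_1^{-9/4}\mathfrak B\qquad\text{for }\tau_1/2\le\tau\le\tau_1+20.\tag{6.1}$$

### 6.1. Estimates away from the final time

Assume in this subsection that $\tau_*-3L>\tau_1+11$. Let $\varpi=\tau^{9/4}\psi(\tau)$, where $\psi$

- rises on $[\tau_1+10,\tau_1+11]$;
- equals 1 until $\tau_*-2L$;
- then decreases exponentially at the rate $L^{-1/2}$;
- is cut off at $\tau_*-L$.

The last cutoff costs $O(e^{-\sqrt L/2})$ and will be ignored. Terms produced by the first are bounded by (6.1) and (4.8). Define
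$$w_l=\big\|\varpi r^{-1/2}|w|_1^*\big\|_{L^2(2^l\le r\le2^{l+1})},\qquad\mathfrak d=\|\varpi d\|_{L^2_t},\qquad\mathfrak M=\mathfrak d+\sup_lw_l+\rho^{20}\mathfrak B.$$

**Proposition 6.2.** *We have $\mathfrak M\lesssim\rho^{20}\mathfrak B$.*

*Proof.* **Step 1: the connection.** For $r\ge R$,
$$\|\varpi\Gamma_1^*\|_r\lesssim C_R\mathfrak d+\sum_{R/2\le2^l\le r}w_l+\tau_*^{C\kappa}r^{1/2}\mathfrak B,\tag{6.2}$$
where only $C_R$ and the last term depend on $R$.

To see this, use (4.1), (4.6), and Cauchy–Schwarz on each dyadic shell. After time $\tau_1+11$, the weight $\varpi$ increases by at most a constant factor along each $Z$-curve. The curves that meet earlier times reach radius $r$ during a time interval of length $O(r)$. By (6.1), their early parts give the last term. By (4.8), the same bound holds for $\Gamma_n^*$ with $\preceq$.

**Step 2: the far region.** We use (4.11) for the three currents
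$$\chi_\rho\varpi^2\tau^{-2}Q[V_0](\cdot,Y_0,X,X),\qquad\chi_\rho\varpi^2Q[V_1](\cdot,Y_0,X,X),\qquad\lambda\chi_\rho\varpi^2Q[V_k](\cdot,Y_K,X,X).$$
The decrease of $\psi$ has a good sign. Let
$$\mathfrak F^2=\int\chi_\rho\varpi^2\big(\mathfrak m+(\psi'/\psi)_-\big)\big(|V_1|^2+\tau^{-2}|w|^2\big).$$

The errors are as follows.

- By (4.8), the terms $(r^{-2}+\tau^{-9/8})|w|_j^*$ in $S_j$ contribute $\preceq\rho^{-1}\mathfrak M^2$.
- By (6.2), the terms $r^{-3}\Gamma_j^*$ contribute $\preceq2^{-l/2}\mathfrak M^2$ on each shell $2^l\ge\rho/2$.
- The term $\tau^{-5}$ contributes $\preceq\mathfrak M$, since $\int\tau^{9/2}\,\tau\,\tau^{-7}d\tau<\infty$.
- For $j=0$ the same bounds hold, since $\Gamma_0\lesssim r\Gamma_1^*$. Its flux through $r\sim\rho$ is $O(\rho^2\tau_1^{-2}\mathfrak M^2)$.

On $r\sim\rho$ and for $j\ge1$, we have $V_j=\partial_t^jW+O(\rho^{-1})|w|_j^*+O(\rho^{-3})|b'|_j$. Freeze $b_0=b(\tau_*-1)$, so that $|b-b_0|\lesssim\tau_1^{-9/8}$. With the fluxes computed on $g_{b_0}$, we obtain
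$$c\,\mathfrak F^2+\Phi_0[\varpi\partial_tW]+\lambda\Phi_K[\varpi\partial_t^kW]\preceq\rho^{-1/2}\mathfrak M^2.\tag{6.3}$$

**Step 3: the region $r\le3\rho$.** Let $u=\varpi\partial_t\theta$. By (6.2), its Sobolev norms on $r\le3\rho$ are $\preceq\rho^3\mathfrak M$. The form $\partial_t\theta$ solves the Einstein equations linearized at $\theta$ exactly. So, linearizing at $\theta_{b_0}$, the Sobolev norms of $F$ and of $V-\varpi\partial_tW$ are
$$\preceq\rho^3\big(L^{-1/2}+\tau_1^{-1}\big)\mathfrak M+\rho^3\mathfrak B\lesssim\rho^{-17}\mathfrak M.$$
In particular the term $\mathfrak E$ in Proposition 3.5 is $\preceq\rho^{-1}\mathfrak M^2$.

We apply that proposition at each frequency and integrate in $\sigma$. By (4.6), $\mathfrak g(r)$ is bounded by $r$ times the right side of (6.2), up to $\rho^{-10}\mathfrak M$. So replacing $V'$ by $V$ in the fluxes costs $\preceq\rho^{-1}\mathfrak M^2$. With (6.3) this gives
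$$\mathfrak F+\mathbf M[V']^{1/2}\le\mathfrak e,\qquad\mathfrak e:=\tau_*^{C\kappa}\rho^{-1/4}\mathfrak M.\tag{6.4}$$
The constant $C$ in $\mathfrak e$ may increase from line to line.

Up to negligible terms, $\Pi_{b_0}V'=\Pi_{b_0}V$ equals $\partial_t(\varpi\Psi)$. Cut it off in a fixed annulus and use (K1) and (4.8). For every fixed radius $\varrho$,
$$\|\partial_t(\varpi\Psi)\|_{H^s(r\le\varrho)}\lesssim\mathfrak e.\tag{6.5}$$

**Step 4: recovering $w$.** We claim that
$$w_l\lesssim\mathfrak e+C_R2^{-l/2}\mathfrak d.\tag{6.6}$$
For $r\le R$ this follows from (4.6). In the region $r\gtrsim\tau_*^{-\kappa}\tau$ it follows from (2.2), (6.2) and (6.4), since $\mathfrak F^2$ controls $\int\varpi^2\tau^{-3}|w|^2$.

In the remaining region, cut $w$ off to $R/2\le r\le\tau_*^{-\kappa}\tau$. On each slice, the Bianchi equations give the Euclidean divergence and curl of its electric and magnetic parts in terms of $\partial_tw$. Let $F_l$ be the norm, with the weight used in $w_l$, of these right sides and of $\partial_tw$. We use $V'$ for $r\le2\rho$ and $V_1$ for $r\ge\rho$. By (4.2), (6.2), (6.4) and the bound on $V-V'$,
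$$F_l\lesssim\mathfrak e+2^{-l}\Big(C_R\mathfrak d+\sum_{R/2\le2^i\le2^{l+1}}w_i\Big)+\tau_*^{-\kappa}w_l.$$

The div–curl system is inverted by a kernel homogeneous of degree $-2$, whose gradient is a Calderón–Zygmund kernel. Therefore
$$w_j\lesssim\mathfrak e+\sum_{2^l\ge R/2}\min\big(1,2^{2(l-j)}\big)F_l\qquad\text{for }2^j\ge R.$$
There are $O(\log\tau_*)$ shells. Consider the supremum of $w_j/(\mathfrak e\log\tau_*+C_R2^{-j/2}\mathfrak d)$. The terms in $w$ on the right contribute $O(R^{-1/2}+\tau_*^{-\kappa}\log\tau_*)$ times this supremum, and are absorbed. This proves (6.6).

**Step 5: zero frequency.** By (K5), applied with $b$ frozen at each time, and by (4.8), the field $\mathcal O_{b_0}(\varpi\Pi_{b_0}\Psi)$ is $O(\mathfrak e)$ in $H^{s''}$ on bounded sets in $r$.

Use Lemma 3.2(a), with $\varrho_0=R+100$, for $|\sigma|\le\sigma_0$. Use (6.5) for $|\sigma|\ge\sigma_0$. With (6.6) this gives
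$$\mathfrak d\lesssim\epsilon\sum_{2^l\le\varrho_1}2^{l/4}w_l+C_\epsilon\mathfrak e\lesssim\epsilon\,C_R\mathfrak d+C_\epsilon\mathfrak e.$$
Choosing $\epsilon$ small gives $\mathfrak d\lesssim\mathfrak e$. Hence $\mathfrak M\lesssim\rho^{20}\mathfrak B+\tau_*^{C\kappa}\rho^{-1/4}\mathfrak M$. Since $\kappa\ll\beta_1$, this concludes the proof of Proposition 6.2. ∎

### 6.2. End of the proof of Theorem 6.1

Let $\mathfrak b$ denote any quantity of the form $L^C\tau_*^{-9/4}\mathfrak B$, with $C$ depending only on $s$. For small $\beta_2$ we have $\mathfrak b\ll\tau_*^{-11/5}$, because $\frac94-\frac1{40}>\frac{11}5$.

By Proposition 6.2, (6.2) and (6.4), there is $\tau_2\in[\tau_*-4L,\tau_*-10]$ with two properties.

- On $\Sigma_{\tau_2}\cap\{r\ge L\}$, $\|V_1\|+\tau^{-1}\|w\|\lesssim\mathfrak b$.
- On $\{\tau_*/2\le\tau\le\tau_2+10,\ r\le100L\}$, the quantities $|w|_n$, $\Gamma_n$ and $d$ are $O(\mathfrak b)$.

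If $\tau_*-3L\le\tau_1+11$, the same holds with $\tau_2=\tau_0+10$, by (6.1).

**Step 1: the near region.** On $\{\tau\ge\tau_2,\ r\le100L\}$ we have $|\theta-\theta_{b_0}|_n\lesssim L^2\eta$. By (K5), $\mathcal O_{b_0}\Pi_{b_0}W=O(L^C\eta^2)$ there. Cut off at time $\tau_2$ and at radius $50L$, extend the source past $\tau_*$, and solve forward. By (K1) and finite speed of propagation, $d\lesssim\mathfrak b$ up to time $\tau_*$.

**Step 2: the region $r\le10L$.** Use (4.11) with $j=\mu=0$ on
$$\{\tau_2\le\tau\le\tau_*,\ \ r\le20L+2(\tau_*-\tau)\},$$
with a cutoff on $[R/2,R]$. The future boundaries are spacelike. The cutoff terms are $O(\mathfrak b^2)$ by Step 1. By (4.1), the source $r^{-3}\Gamma_0$ is absorbed exactly as in (3.4). With (4.8), we obtain $|w|_n\lesssim\mathfrak b$ on $r\le10L$ up to time $\tau_*$.

**Step 3: the region $r\ge L$.** Apply the energy estimate with multiplier $X$ to $V_1$ and $\tau^{-1}V_0$ on $[\tau_2,\tau_*]$, with a cutoff at $r\sim L$. The cutoff terms are bounded by Step 2.

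For the sources we use (BA2). The term $(r^{-2}+\tau^{-9/8})|w|_1^*$ is $O(L^{-1}\tau_*^{-11/5})$ in $L^1_\tau L^2$. As in the last term of (6.2), on this time interval $\|\Gamma_1^*\|_r\preceq r^{1/2}\tau_*^{-11/5}$. So $r^{-3}\Gamma_1^*$ is $\preceq L^{-1/2}\tau_*^{-11/5}$ in $L^1_\tau L^2$. The term $\tau^{-5}$ is negligible.

Finally we apply (2.2) on $\Sigma_{\tau_*}$. By (4.2) and (4.9), $\|\operatorname{div}w\|_{L^2(r\ge L)}\preceq L^{-1/2}\tau_*^{-11/5}$. Altogether,
$$\mathfrak D(\tau_*)\lesssim\mathfrak b+\tau_*^{C\kappa}L^{-1/2}\tau_*^{-11/5}.$$
For large $\tau_0$ this concludes the proof of Theorem 6.1. ∎

## 7. Proof of the main results

### 7.1. Proof of Theorem 1.3

**Step 1: global existence.** The bootstrap assumptions are strictly improved by (4.9) and Theorems 5.1 and 6.1. Under them the slices have bounded geometry. So local existence, Lemma 4.2 and the ODEs of Section 4.2 extend the solution and its charts beyond any finite $\tau_*$. The norms are continuous in $\tau_*$. Hence the assumptions hold for all time.

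**Step 2: asymptotics.** Since $|b'|\le t^{-17/8}$, the parameters converge at the rate $t^{-9/8}$. Together with $|\check\theta|_n\lesssim r^2\eta$, this proves (1). Statement (2) follows from (BA1) and Lemma 4.1.

The metrics $\tau^{-2}\gamma(\tau)$ converge at the rate $\tau^{-1/8}$. This holds in Gaussian coordinates, and in the coordinates $x/t$ away from $x=0$. The transition maps converge by (4.4), and the rescaled diameter of $\{r\le\epsilon t\}$ is $O(\epsilon)$. This proves (3).

The spheres of constant $t$ and $r=r_0$ are trapped in Kerr, and hence for $g$. A causal curve cannot reenter $\mathcal M$, because $\mathcal M$ is itself a development of $\Sigma$.

**Step 3: completeness.** Let $\tilde X$ equal $X$ outside the radial charts. Inside them, let
$$\tilde X=e_0+\chi_{out}(T^\circ-e_0)+\chi(r/R)(X-e_0).$$
Here $T^\circ$ has the Kerr frame components of $\partial_t$, and $\chi$ rises on $[1,2]$. Since $\chi'\ge0$, the symmetric part of $\nabla\tilde X$ is a nonnegative tensor plus $O((R\tau)^{-1})+O(\tau^{-9/8})$. The first constant is independent of $R$.

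Consider a causal geodesic with momentum $p$ that reaches no $\mathcal A_i$. Then $\tau\to\infty$ along it. Its energy $E=-g(p,\tilde X)$ satisfies $dE/d\tau\le C|p|/(R\tau)$.

Outside a small conic neighborhood of $\mathcal Z$ we have $|p|\le CE$. Inside it, if $|p|$ is large, Step 1 of Lemma 3.3 shows that $|p|$ was at least twice as large a fixed time earlier. Thus $M(\tau)=\sup_{\tau'\le\tau}|p|$ satisfies
$$M(\tau)\le C_p+\frac CR\int^\tau M(\tau')\frac{d\tau'}{\tau'}.$$
So $|p|\lesssim\tau^{C/R}$, and the affine length, which is comparable to $\int d\tau/|p|$, is infinite. This concludes the proof of Theorem 1.3. ∎

### 7.2. Proof of Proposition 1.4

We follow the gluing scheme of [CCI], with a hyperboloid in place of a hyperplane. Rescale lengths by $\epsilon=1/\tau_0$. Let $\Omega\subset\mathbb H^3$ be a large ball with the balls $B(y_i,c_0)$ removed. Near the $i$-th inner boundary we use the rescaled data of $g_{b_i}$. Their linearized Poincaré charges about the origin are the momentum $\epsilon m_iy_i$ and zero angular momentum, up to $O(\epsilon^2)$.

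Near the outer boundary and beyond, we use an outgoing Kerr–Schild metric of mass $\epsilon M$, boosted and translated. Its ten parameters $\mathbf p$ range over a fixed small ball. The center of the ball has momentum $\epsilon\sum m_iy_i$, no translation and no spin. The charges divided by $\epsilon$ are local coordinates in $\mathbf p$.

The Kerr–Schild term is $O(\epsilon/r)\,\ell\otimes\ell$, where $\ell$ is null and points within an angle $O(1/r)$ of the outgoing radial direction. In a frame adapted to $\mathbb H^3$, the form $\ell$ and all its derivatives are $O(1/r)$. Since $r\sim e^{\mathrm{dist}(y,y_1)}$, the outer data differ from those of the hyperboloid by $O(\epsilon e^{-3\,\mathrm{dist}(y,y_1)})$, with all derivatives.

Patching with cutoffs leaves an $O(\epsilon)$ error in the constraints, compactly supported in $\Omega$. The local deformation theorem of Corvino–Schoen and Chruściel–Delay [CS, CD] gives a smooth correction supported in $\bar\Omega$. It is $O(\epsilon)$ in $C^{k_*}$ and continuous in $\mathbf p$. It solves the constraints modulo the ten-dimensional space of Killing initial data of the hyperboloid.

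By the divergence theorem, the remaining obstruction equals the outer charges minus the sum of the inner charges, up to $O(\epsilon^2)$. By Brouwer's theorem it vanishes for some $\mathbf p$.

After scaling back, the left side of (1.1) vanishes near the holes. Elsewhere it is $O(\tau_0^{-1-j}e^{-3\,\mathrm{dist}(y,y_1)})$, which is less than half the right side for large $\tau_0$.

Within the exact Kerr end, we bend the slice to the past so that it becomes a Boyer–Lindquist slice near infinity. The resulting data are asymptotically flat, and their development contains $\Sigma$. This concludes the proof of Proposition 1.4. ∎

## References

- [AAB] S. Aksteiner, L. Andersson, T. Bäckdahl, *New identities for linearized gravity on the Kerr spacetime*, arXiv:1601.06084.
- [AHW] L. Andersson, D. Häfner, B. Whiting, *Mode analysis for the linearized Einstein equations on the Kerr metric: the large $a$ case*, 2022.
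- [AMPW] L. Andersson, S. Ma, C. Paganini, B. Whiting, *Mode stability on the real axis*, J. Math. Phys. 58 (2017).
- [AM] L. Andersson, V. Moncrief, *Future complete vacuum spacetimes*, in: The Einstein equations and the large scale behavior of gravitational fields, Birkhäuser, 2004.
- [AH] D. Arnold, K. Hu, *Complexes from complexes*, Found. Comput. Math. 21 (2021).
- [CK] D. Christodoulou, S. Klainerman, *The global nonlinear stability of the Minkowski space*, Princeton, 1993.
- [CCI] P. Chruściel, J. Corvino, J. Isenberg, *Construction of N-body initial data sets in general relativity*, arXiv:1004.1355.
- [CD] P. Chruściel, E. Delay, *On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications*, Mém. Soc. Math. Fr. 94 (2003).
- [CS] J. Corvino, R. Schoen, *On the asymptotics for the vacuum Einstein constraint equations*, J. Differential Geom. 73 (2006).
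- [DHRT] M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor, *Quasilinear wave equations on Kerr black holes in the full subextremal range $|a|<M$*, 2024.
- [DR1] M. Dafermos, I. Rodnianski, *A proof of the uniform boundedness of solutions to the wave equation on slowly rotating Kerr backgrounds*, Invent. Math. 185 (2011).
- [DR2] M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, XVIth ICMP, 2010.
- [F] H. Friedrich, *On the existence of n-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure*, Comm. Math. Phys. 107 (1986).
- [GKS] E. Giorgi, S. Klainerman, J. Szeftel, *Wave equations estimates and the nonlinear stability of slowly rotating Kerr black holes*, Pure Appl. Math. Q. 20 (2024).
- [H1] P. Hintz, *Nonlinear stability of subextremal Kerr black holes*, arXiv:2606.28253.
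- [H2] P. Hintz, *Gluing small black holes along timelike geodesics I–III*, 2023–2024.
- [H3] P. Hintz, *Black hole gluing in de Sitter space*, Comm. Partial Differential Equations 46 (2021).
- [HW] S. Hollands, R. Wald, *Stability of black holes and black branes*, Comm. Math. Phys. 321 (2013).
- [KS] S. Klainerman, J. Szeftel, *Kerr stability for small angular momentum*, Pure Appl. Math. Q. 19 (2023).
- [MS] S. Ma, J. Szeftel, *Energy-Morawetz estimates for Teukolsky equations in perturbations of Kerr*, 2026.
- [Mi] P. Millet, *Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$*, arXiv:2302.06946.
- [SW1] D. Shen, J. Wan, *Formation of multiple black holes from Cauchy data*, arXiv:2506.16117.
- [SW2] D. Shen, J. Wan, *Cauchy data for formation of multiple black holes with prescribed ADM parameters*, arXiv:2601.01517.
- [ST] Y. Shlapentokh-Rothman, R. Teixeira da Costa, *Boundedness and decay for the Teukolsky equation on Kerr in the full subextremal range $|a|<M$*: *frequency space analysis* (2020) and *physical space analysis* (2023).
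- [Sm] K. T. Smith, *Formulas to represent functions by their derivatives*, Math. Ann. 188 (1970).
- [StW] J. Stewart, M. Walker, *Perturbations of space-times in general relativity*, Proc. Roy. Soc. A 341 (1974).
- [Sz] J. Szeftel, *Kerr stability in the full subextremal range*, arXiv:2609.40068.
- [Te] S. Teukolsky, *Perturbations of a rotating black hole I*, Astrophys. J. 185 (1973).
- [TP] S. Teukolsky, W. Press, *Perturbations of a rotating black hole III*, Astrophys. J. 193 (1974).
- [V] A. Vasy, *Microlocal analysis of asymptotically hyperbolic and Kerr–de Sitter spaces*, Invent. Math. 194 (2013).
- [Wa] R. Wald, *On perturbations of a Kerr black hole*, J. Math. Phys. 14 (1973).
- [Wg] J. Wang, *Future stability of the 1+3 Milne model for the Einstein–Klein–Gordon system*, Class. Quantum Grav. 36 (2019).
- [Wh] B. Whiting, *Mode stability of the Kerr black hole*, J. Math. Phys. 30 (1989).
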